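# Efficiency Bounds and Bayesian Empirical Likelihood with Exponentially Many Moment Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Empirical likelihood (EL) has been extended to exponentially many moment conditions, but the precision that so many conditions can deliver has not been determined. We find the exact asymptotic minimax risk when an informative condition lies among $r$ arbitrarily dependent candidates and $n^{-1}\log r\to R$. For bounded estimating equations, the optimal variance is the largest classical variance among moment functions within conditional EL divergence $R$ of the informative one. For conditional moment restrictions, it is Chamberlain's bound after the least favorable removal of $R$ nats of Shannon information from the relevant instrument. Both formulas hold up to a sharp threshold $R^*$, beyond which honest root-$n$ inference is impossible even though the informative condition is strong. Both bounds are attained by a sequential Bayesian EL posterior whose credible intervals have asymptotically exact coverage.

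## 1 Introduction

EL (Owen, 2001) turns moment conditions into a likelihood. With a fixed number of conditions its theory is complete. Chamberlain (1987) found the smallest attainable variance, the EL estimator attains it (Qin and Lawless, 1994), and EL can be combined with a prior (Lazar, 2003). Donald, Imbens and Newey (2003), Hjort, McKeague and Van Keilegom (2009) and Shen and Xu (2026) let the number of conditions grow as a fractional power of the sample size $n$.

Regularization admits far more conditions; see Shi (2016), Chang, Tang and Wu (2018) and Chang, Chen, Tang and Wu (2021). Our starting point is Chang, Tang and Zhu (2024), who penalize the Lagrange multiplier and sample from the resulting posterior, aiming to keep the efficiency gains offered by $r\gg n$ conditions. Their theory requires $\log r=o(n^{1/3})$ and bounds on the eigenvalues of the $r\times r$ covariance matrix. Their posterior is centered at a biased estimator, and its variance is not compared with a lower bound. Three questions therefore remain. How many conditions can be used? What precision do they allow? Can a posterior deliver that precision with correct coverage?

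A second line of work learns a few good conditions from separate observations. Belloni, Chen, Chernozhukov and Hansen (2012) obtain efficiency in linear instrumental variable models when the sparsity times $\log r$ is $o(n)$. Chen, Chen and Lewis (2020) allow any consistent learner. Gao, Hu, Liu and Zhou (2026) learn an efficient combination for EL sequentially, assuming that conditional covariances converge. These efficiency results concern problems in which the best combination can be learned consistently, so that the classical bound applies. Mikusheva and Sun (2022) give an identification threshold for the different problem of many weak instruments.

We answer the three questions when $n^{-1}\log r\to R\in[0,\infty)$. For $R>0$, consistent learning can be impossible and the classical bound is in general unattainable. Theorems 2 and 3 give the bounds that replace it, with exact constants. Theorem 4 identifies the critical value of $R$. To our knowledge, no such bounds or thresholds were known for moment models. Theorem 1 supplies the inferential tool: randomly withholding a small fraction of the data from a sequential learner calibrates the EL posterior, whether or not the learner converges.

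Several ingredients are borrowed.

- The lower bounds use soft covering (Wyner, 1975; Cuff, 2013).
- The learners use multiplicative updates (Cesa-Bianchi, Mansour and Stoltz, 2007), a minimax argument in the spirit of Blackwell (1956), the redundancy bound for Bayes mixtures (Barron, 1987), and stratification on forecasts (Foster and Hart, 2023).
- Lemma 3 is a conditional form of a duality of Honda and Takemura (2010). The optimization in Theorem 3 resembles those of Witsenhausen and Wyner (1975) and Makhdoumi et al. (2014).
- Randomization is used for selective inference by Tian and Taylor (2018). Our version exploits the fact that a smooth prior neutralizes adaptivity; compare Le Cam and Yang (2000). It avoids the variance-stabilizing weights of Hadad et al. (2021).

Section 2 presents the models and algorithms, and Section 3 gives an example. The theory is in Section 4, followed by a discussion in Section 5. The supplementary material contains the proofs.

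*Notation.* The parameter space $\Theta\subset\mathbb R^p$ is compact and convex, $p$ is fixed, and $\theta_0$ is an interior point. For a vector function $f$ on $\Theta$, let $\|f\|_\infty=\sup|f|$ and $\|f\|=\|f\|_\infty+\sup|\nabla f|+\mathrm{Lip}(\nabla f)$. We call $f$ *degenerate* if $f(\theta_0)=0$ and either $f$ has another zero in $\Theta$ or $\nabla f(\theta_0)$ has rank below $p$. We write KL, TV and $I$ for relative entropy, total variation distance and mutual information, $\mathcal L$ for a law, and $a^{\otimes2}=aa^\top$. A *loss* $\ell$ is nonnegative, bounded, continuous and symmetric, with convex sublevel sets. With $\zeta$ standard Gaussian in $\mathbb R^p$, put $\Psi(J)=\mathbb E\,\ell(J^{-1/2}\zeta)$.

## 2 Methodology

### 2.1 Two Models

We observe independent copies $x_1,\dots,x_n$ of $x\sim P$. In each setting below, $\mathcal M_n$ is the full model. The subclass $\mathcal P_n(\epsilon)$ expresses that one unknown candidate has approximately the law $Q$.

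**Model G (general estimating equations).** There are $r$ blocks of $q$ estimating functions, with $q$ fixed. We regard block $j$ as a random function $X_j:\Theta\to\mathbb R^q$ with values in a known set $\mathcal K$, and put $x=(X_1,\dots,X_r)$. Let $\mathcal M_n$ contain all pairs $(P,\theta)$ such that $P$ is a law on $\mathcal K^r$ and $\mathbb E_PX_j(\theta)=0$ for every $j$. Define
$$\mathcal P_n(\epsilon)=\big\{(P,\theta)\in\mathcal M_n:\ |\theta-\theta_0|\le\epsilon,\ \min_j\mathrm{TV}\{\mathcal L_P(X_j),Q\}\le\epsilon\big\}.$$

**Model C (conditional moment restrictions).** Here $x=(d,z)$, where $z=(z_1,\dots,z_r)$ lists candidate instruments, and $d$ and each $z_j$ have fixed dimension. For a known $\mathbb R^q$-valued residual $\rho$, let $\mathcal M_n$ contain all $(P,\theta)$ with
$$\mathbb E_P\{\rho(d;\theta)\mid z\}=0,\qquad \mathbb E_P\|\rho(d;\cdot)\|^4\le K_1 .$$
Call a law *ideal* if, for some $j$, $(z_j,d)\sim Q$ and $d$ is independent of $z$ given $z_j$. Let $\mathcal P_n(\epsilon)$ contain the pairs in $\mathcal M_n$ for which $|\theta-\theta_0|\le\epsilon$ and $P$ is within total variation $\epsilon$ of an ideal law.

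Neither model restricts the dependence among the candidates. None of the algorithms uses $Q$, $\theta_0$ or the identity of the informative candidate.

### 2.2 Sequential Bayesian Empirical Likelihood

A *learner* maps $x_i$ and the earlier observations shown to it into a function $h_i:\Theta\to\mathbb R^{\bar q}$, where $\bar q$ is fixed. Any auxiliary randomization is included in $x_i$. Fix $\delta\in(0,1/4]$ and a continuous prior density $\pi_0$ that is positive on $\Theta$. Fix also a sequence $\psi_1=0,\psi_2,\dots$ that is dense in $C(\Theta;\mathbb R^{\bar q})$ and satisfies $\|\psi_l\|_\infty\le l$.

**Algorithm 1 (sequential Bayesian EL).**

1. Put $N=\lceil n^{1/5}\rceil$. Draw $\xi_1,\dots,\xi_N$ independently and uniformly from $(1-2\delta,1-\delta)$, and hide them from the learner.
2. For $i=1,\dots,n$, compute $h_i$ from $x_i$ and $o_1,\dots,o_{i-1}$. Let $\langle h_i\rangle$ be the first $l\le N$ minimizing $\|h_i-\psi_l\|_\infty$. With probability $\xi_{\langle h_i\rangle}$, show the observation by setting $o_i=x_i$. Otherwise set $o_i=\emptyset$.
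3. Output the posterior $\pi^\dagger(\theta)\propto\pi_0(\theta)e^{-F_n(\theta)}$ and its mean $\hat\theta_n$, where
$$F_n(\theta)=\sup_{\lambda}\sum_{i=1}^n\log\{1+\lambda^\top h_i(\theta)\}$$
and $\lambda$ ranges over the vectors that make every argument positive.

All $n$ observations enter the likelihood. If the posterior is undefined, the output is arbitrary.

### 2.3 Learning Algorithms

Each learner has an integer level $m$ and is run with $\delta=1/(4m)$.

For Model G, let $\Phi$ be the set of continuous $\phi:\mathcal K^2\to(0,\infty)$ that are affine in the first argument and satisfy $\phi(w,w)=1$. These are EL factors $1+\lambda_w(x-w)$ whose multiplier depends on $w$. Let $\phi_1,\phi_2,\dots$ be dense in $\Phi$ for the supremum norm.

**Algorithm 2 (Model G).** Start with weights $\omega_{l,j}=1/r$ for $l\le m$ and $j\le r$. At step $i$:

1. Compute $W_{i,l}=\sum_j\omega_{l,j}X_{i,j}$ for each $l$.
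2. Set $h_i=(W_{i,1},\dots,W_{i,m})+m^{-1/2}\varepsilon_i$, where $\varepsilon_i$ is a vector of independent random signs.
3. If $x_i$ is shown, multiply each $\omega_{l,j}$ by $\phi_l(X_{i,j},W_{i,l})$.

Because $\phi_l$ is affine, the weights continue to sum to one over $j$.

For Model C, let $[d]$ and $[z_j]$ denote cells of partitions into $m$ sets. The partitions are nested in $m$ and generate the Borel sets. Consider a Bayesian working model in which $j$ is uniform and $[d]$ given $z$ is multinomial with probabilities depending only on $[z_j]$. These probabilities have independent uniform Dirichlet priors. Let $\mathbb W$ be the set of vectors of $m$ positive integers with sum at most $m^2+m$.

**Algorithm 3 (Model C).** At step $i$:

1. Compute the predictive probability $p_i(k)$ of $[d_i]=k$, given $z_i$ and the shown observations.
2. Set $w_i=(\lfloor m^2p_i(k)\rfloor+1)_{k\le m}$. With probability $\delta$, replace it by a uniform draw from $\mathbb W$.
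3. Set $h_i(\theta)=(1\{w_i=w\}\rho(d_i;\theta))_{w\in\mathbb W}$.

## 3 An Example

Let the instrument $z$, regressor $u$ and error $e$ be symmetric random signs. Suppose $\mathbb E(u\mid z)=\beta z$ with $\beta\in(0,1]$, $e$ is independent of $(z,u)$, and $y=\theta_0u+e$ with $\theta_0=0$. The classical information is $\beta^2$. Write $\mathrm{kl}(\beta,\beta')$ for the relative entropy between signs with means $\beta$ and $\beta'$.

For Model G, take $X(\theta)=z(y-\theta u)$ and $\mathcal K=\{\theta\mapsto a-b\theta:|a|,|b|\le1\}$. For Model C, take $\rho=y-\theta u$. In both models the threshold is $R^*=\mathrm{kl}(\beta,0)$, the Shannon capacity of the first stage. For $R<R^*$, the exact minimax information is
$$\beta_R^2\quad\text{in Model G},\qquad\qquad \beta^2(1-R/R^*)\quad\text{in Model C},\tag{1}$$
where $\beta_R\in(0,\beta]$ solves $\mathrm{kl}(\beta,\beta_R)=R$. In Model C, not knowing the relevant instrument therefore costs $(\log r)/R^*$ observations, to first order. Section F verifies (1).

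## 4 Theoretical Analysis

### 4.1 Properties of the Posterior Distribution

Let the data have law $P_n$ and true parameter $\theta_n\to\theta_0$. Write $\mathbb E_{i-1}$ for expectation given $\xi$ and everything before step $i$. Define
$$M_n(\theta)=\frac1n\sum_i\mathbb E_{i-1}h_i(\theta),\qquad V_n=\frac1n\sum_i\mathbb E_{i-1}h_i(\theta_n)^{\otimes2},$$
together with $\Gamma_n=\nabla M_n(\theta_n)$ and $H_n=\Gamma_n^\top V_n^{-1}\Gamma_n$.

**Condition 1.** There are constants $K_0,c_0>0$ such that:

(a) for every history, $\mathbb E_{i-1}h_i(\theta_n)=0$ and $\mathbb E_{i-1}\|h_i\|^4\le K_0$;

(b) with probability tending to one, $\lambda_{\min}(V_n)\ge c_0$ and $|M_n(\theta)|\ge c_0|\theta-\theta_n|$ for all $\theta\in\Theta$.

**Theorem 1.** *Under Condition 1, $\mathrm{TV}\{\pi^\dagger,\mathcal N(\hat\theta_n,n^{-1}H_n^{-1})\}\to0$ in probability. Moreover, for every bounded continuous $f$,*
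$$\mathbb Ef\{n^{1/2}(\hat\theta_n-\theta_n),H_n\}-\mathbb Ef(H_n^{-1/2}\zeta,H_n)\to0,$$
*where $\zeta$ is independent of $H_n$. In particular, equal-tailed credible intervals for any $c^\top\theta$ with $c\neq0$ have asymptotically exact coverage.*

The theorem places no restriction on $r$, and $H_n$ may remain random in the limit. This freedom is needed when $R>0$, since the learner need not settle down.

From now on, $n^{-1}\log r\to R\in[0,\infty)$. A *local sequence* is a sequence $(P_n,\theta_n)\in\mathcal P_n(\epsilon_n)$ with $\epsilon_n\to0$. For a possibly randomized estimator $\tilde\theta_n$, put
$$\mathcal R_n(\tilde\theta_n,\epsilon)=\sup_{(P,\theta)\in\mathcal P_n(\epsilon)}\mathbb E_P\,\ell\{n^{1/2}(\tilde\theta_n-\theta)\}.$$

### 4.2 The Efficiency Bound for General Estimating Equations

For a $\mathcal K$-valued random function $W$, let $\Gamma(W)=\mathbb E\nabla W(\theta_0)$ and $V(W)=\mathbb EW(\theta_0)^{\otimes2}$.

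**Condition 2.** The set $\mathcal K$ is convex, closed in $C^1(\Theta;\mathbb R^q)$ and bounded in $\|\cdot\|$. For $X\sim Q$, $\mathbb EX(\theta_0)=0$ and $V(X)$ is nonsingular.

Fix $c\ne0$. The classical optimal variance for estimating $c^\top\theta$ from the moment function $W$ is
$$\sigma^2(W)=\inf\{a^\top V(W)a:\ \Gamma(W)^\top a=c\}.$$
Let $\mathcal C$ be the set of joint laws of $(X,W)$ on $\mathcal K^2$ with $X\sim Q$ and $\mathbb EW(\theta_0)=0$. Define
$$\mathcal D(X,W)=\min_\mu\ \mathbb E\,\mathrm{KL}\{\mathcal L(X\mid W)\,\|\,\mu_W\},$$
where $\mu$ ranges over kernels such that $\mu_w$ is a law on $\mathcal K$ with mean $w$. This is the population log-EL ratio for the hypothesis $\mathbb E(X\mid W)=W$. Finally, put
$$\sigma^2_R=\sup\{\sigma^2(W):\ \mathcal L(X,W)\in\mathcal C,\ \mathcal D(X,W)\le R\},\tag{2}$$
$$R^*=\inf\{\mathrm{KL}(Q\,\|\,Q'):\ Q'\text{ is a law on }\mathcal K\text{ with degenerate mean}\},\tag{3}$$
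with $\inf\emptyset=\infty$.

**Theorem 2.** *In Model G, assume Condition 2 and $R<R^*$. Let $\ell(u)=\ell_0(c^\top u)$ for a loss $\ell_0$ on $\mathbb R$. Then $\sigma_R<\infty$, and the following hold with $B=\mathbb E\,\ell_0(\sigma_R\zeta_1)$.*

*(i) For every $\epsilon>0$ and every sequence of estimators, $\liminf_n\mathcal R_n(\tilde\theta_n,\epsilon)\ge B$.*

*(ii) Run Algorithm 1 with Algorithm 2. For all sufficiently large $m$, Condition 1 holds along every local sequence, so that Theorem 1 applies. Furthermore,*
$$\lim_{m\to\infty}\ \lim_{\epsilon\downarrow0}\ \limsup_{n\to\infty}\ \mathcal R_n(\hat\theta_n,\epsilon)=B.$$

Part (i) covers every estimator, including those that know $Q$. The EL divergence in (2) is thus a feature of the estimation problem itself.

### 4.3 The Efficiency Bound for Conditional Moment Restrictions

Let $(T,D)\sim Q$, and abbreviate $\rho(D;\cdot)$ to $\rho$.

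**Condition 3.** $\mathbb E\{\rho(\theta_0)\mid T\}=0$, $\mathbb E\|\rho\|^4<K_1$ and $I(T;D)<\infty$. The eigenvalues of $\mathbb E\{\rho(\theta_0)^{\otimes2}\mid T\}$ are bounded away from zero.

A *garbling* is a random variable $W$ that is independent of $D$ given $T$. With $G(W)=\mathbb E\{\nabla\rho(\theta_0)\mid W\}$ and $\Sigma(W)=\mathbb E\{\rho(\theta_0)^{\otimes2}\mid W\}$, its Chamberlain information is
$$J(W)=\mathbb E\{G(W)^\top\Sigma(W)^{-1}G(W)\}.$$
The Shannon information lost by garbling is $I(T;D\mid W)=I(T;D)-I(W;D)$. Call $W$ *degenerate* if $J(W)$ is singular, or if $\mathbb E\{\rho(\theta_1)\mid W\}=0$ almost surely for some $\theta_1\ne\theta_0$. For Model C, put
$$R^*=\inf\{I(T;D\mid W):\ W\text{ is a degenerate garbling}\}.\tag{4}$$

**Theorem 3.** *In Model C, assume Condition 3 and $R<R^*$. For every loss $\ell$, statements (i) and (ii) of Theorem 2 hold with Algorithm 3 in place of Algorithm 2 and with*
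$$B=\sup\big\{\Psi(J(W)):\ W\text{ is a garbling},\ I(T;D\mid W)\le R\big\}.\tag{5}$$

### 4.4 How Many Conditions Can Be Used

Confidence sets $\mathcal S_n$ are *honest* if $\liminf_n\inf_{(P,\theta)\in\mathcal M_n}P(\theta\in\mathcal S_n)\ge1-\alpha$.

**Theorem 4.** *Consider Model G under Condition 2, or Model C under Condition 3.*

*(i) If $R<R^*$, there are honest confidence sets with diameter $O_{\rm p}(n^{-1/2})$ along every local sequence.*

*(ii) If $R>R^*$, then for all honest $\mathcal S_n$, all $\epsilon>0$ and all positive $s_n=o(n^{-1/4})$,*
$$\liminf_n\sup_{(P,\theta)\in\mathcal P_n(\epsilon)}P(\mathrm{diam}\,\mathcal S_n\ge s_n)\ge1-2\alpha.$$
*If the moment functions are affine in $\theta$, this also holds with $s_n$ equal to some positive constant.*

**Corollary 1.** *In Theorems 2 and 3, the bound at $R=0$ is the classical bound for the informative candidate. In addition:*

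*(i) In Model G, if $\mathcal K=-\mathcal K$, then $R^*\le\log2$ and $\sigma_R^2\ge\sigma^2(X)/(1-R/\log2)$.*

*(ii) In Model C, if $\mathbb E\rho(\theta)=0$ for all $\theta$, then $R^*\le I(T;D)$ and $B\ge\Psi[\{1-R/I(T;D)\}J(T)]$.*

In these two cases, the classical bound is attainable if and only if $\log r=o(n)$. In case (i), each doubling of $r$ costs at least one observation, to first order.

## 5 Discussion

Formulas (2)–(5) determine the precision available from exponentially many moment conditions and the point at which root-$n$ inference ends. For $R=0$, the theorems give a calibrated and efficient posterior under $\log r=o(n)$, with no condition on the joint covariance matrix of the candidates.

The results have limitations. The bounds are worst cases over the dependence among candidates, and a specified dependence may allow more precision. Model G requires bounded functions, and its bound depends on $\mathcal K$. We have not treated growing $p$ or the boundary case $R=R^*$. For fixed $m$ the learners need $O(nr)$ operations, the order of reading the data, but their constants are large. They establish attainability, and we make no claim about finite-sample performance. Theorem 1 also applies to cheaper learners, including approximate MCMC versions of Algorithm 3, whenever Condition 1 holds.

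# Supplementary Material

Throughout, $C$ is a constant that does not depend on $n$, and "w.p.a.1" means with probability approaching one.

## A Preliminaries and Discussion of the Conditions

By the Cauchy–Schwarz inequality,
$$\Big|\int f\,d(P-P')\Big|^2\le2\,\mathrm{TV}(P,P')\int|f|^2\,d(P+P').\tag{A.1}$$

Let $\mathcal A$ be the set of linear maps
$$Af=\int_0^1\nabla f\{\theta_0+s(\theta-\theta_0)\}\,b\,ds,\qquad |b|=1,\quad\theta=\theta_0+|\theta-\theta_0|b\in\Theta .$$
This set is compact in the operator norm induced by $\|\cdot\|$. A function vanishing at $\theta_0$ is degenerate exactly when $Af=0$ for some $A\in\mathcal A$. A garbling is degenerate exactly when $\mathbb E(A\rho\mid W)=0$ for some $A\in\mathcal A$. We also have
$$\sup_{\theta\ne\theta'}\ \inf_{A\in\mathcal A}\ \sup_{\|f\|\le1}\Big|\frac{f(\theta)-f(\theta')}{|\theta-\theta'|}-Af\Big|\to0\quad\text{as }\theta'\to\theta_0 .\tag{A.2}$$
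Indeed, the quotient is the same integral with $\theta'$ in place of $\theta_0$, and every sequence has a subsequence along which $\theta$ and $b$ converge.

By (A.1), Pinsker's inequality and compactness of $\mathcal A$, we have $R^*>0$ whenever $\mathbb EX$ (in Model G) or $T$ (in Model C) is not degenerate. Under Condition 2, $\mathcal K$ is compact in $C^1$ by the Arzelà–Ascoli theorem. Condition 3 allows unbounded data, including Gaussian instrumental variable designs.

We use four standard results.

- *Minimax theorem* (Sion, 1958). Suppose $f(x,y)$ is convex and continuous in $x$ on a compact convex set, and concave and continuous in $y$ on a convex set. Then $\min_x\sup_yf=\sup_y\min_xf$.
- *Local asymptotic minimax theorem* (van der Vaart, 1998, Theorem 8.11). Suppose a family indexed by $\Delta\in\mathbb R^p$ is differentiable in quadratic mean at $0$ with nonsingular information $J$. Then any estimators $\tilde\Delta_n$ satisfy $\sup_S\liminf_n\max_{t\in S}\mathbb E_{t/\sqrt n}\,\ell(n^{1/2}\tilde\Delta_n-t)\ge\Psi(J)$, where $S$ ranges over finite sets.
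- *Anderson's lemma.* $\Psi$ is nonincreasing in the matrix order.
- Mutual information is the increasing limit of its values on nested finite partitions that generate the Borel sets.

By a diagonal argument, the upper bounds in Theorems 2 and 3 need only be proved along local sequences and their subsequences.

## B Proof of Theorem 1

Let $\bar h=n^{-1}\sum_ih_i$ and $S_n=n^{1/2}\bar h(\theta_n)$. The following lemma is proved in Section G.1.

**Lemma 1.** *Under Condition 1(a), $(S_n,V_n,\Gamma_n)$ is tight. Every weak limit $(S,V,\Gamma)$ satisfies $\mathcal L(S\mid V,\Gamma)=\mathcal N(0,V)$.*

Condition 1(a) gives $\max_i\|h_i\|=O_{\rm p}(n^{1/4})$ and $n^{-1}\sum_i\|h_i\|^4=O_{\rm p}(1)$. The martingale average $\nabla\bar h-\nabla M_n$ is $o_{\rm p}(1)$ at each point and has Lipschitz constant $O_{\rm p}(1)$. It is therefore $o_{\rm p}(1)$ uniformly on $\Theta$.

Write $\theta=\theta_n+n^{-1/2}s$. By Condition 1(b), w.p.a.1,
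$$n^{1/2}|\bar h(\theta)|\ge c_0|s|/2-|S_n|\quad\text{for all }\theta\in\Theta.\tag{B.1}$$
Uniformly for bounded $s$, we also have $n^{1/2}\bar h(\theta)=S_n+\Gamma_ns+o_{\rm p}(1)$ and $n^{-1}\sum_ih_i(\theta)^{\otimes2}=V_n+o_{\rm p}(1)$.

For $\lambda=n^{-1/2}v$, a Taylor expansion gives, uniformly for bounded $(s,v)$,
$$\sum_i\log\{1+\lambda^\top h_i(\theta)\}=v^\top(S_n+\Gamma_ns)-\tfrac12v^\top V_nv+o_{\rm p}(1).$$
The left side is concave in $v$. The quadratic has curvature at least $c_0$ and a maximizer of order $O_{\rm p}(1)$. Hence, uniformly for bounded $s$,
$$F_n(\theta)=\tfrac12(S_n+\Gamma_ns)^\top V_n^{-1}(S_n+\Gamma_ns)+o_{\rm p}(1).\tag{B.2}$$

For arbitrary $\theta$, take $\lambda$ of length $n^{-1/2}$ in the direction of $\bar h(\theta)$. Since $\log(1+t)\ge t-t^2$ for $|t|\le1/2$, (B.1) gives
$$F_n(\theta)\ge c_0|s|/2-O_{\rm p}(1)\quad\text{uniformly on }\Theta.\tag{B.3}$$

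Condition 1 keeps the eigenvalues of $H_n$ away from zero and infinity w.p.a.1. Use (B.2) on large balls and (B.3) outside them. The posterior density of $s$ then differs from that of
$$\mathcal N(-H_n^{-1}\Gamma_n^\top V_n^{-1}S_n,\ H_n^{-1})$$
by $o_{\rm p}(1)$ in $L_1\{(1+|s|)\,ds\}$. This proves the first claim and shows that
$$n^{1/2}(\hat\theta_n-\theta_n)=-H_n^{-1}\Gamma_n^\top V_n^{-1}S_n+o_{\rm p}(1).$$
The second claim follows from Lemma 1 along subsequences. The coverage statement follows from the two claims. $\Box$

## C Proof of Theorem 2

We need three lemmas, proved in Sections G.2–G.4.

The first concerns the following construction. Let $\Lambda_\Delta$, for $\Delta$ near $0\in\mathbb R^p$, be laws of a pair $(U,X)$, and let $\mu(\cdot\mid U)$ be a kernel. Under $P_{j,\Delta}$, we have $(U,X_j)\sim\Lambda_\Delta$, and the other $X_k$ are conditionally independent draws from $\mu(\cdot\mid U)$. Under $P_{0,\Delta}$, $U$ has the same law and all $r$ variables are such draws.

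**Lemma 2.** *Suppose that $d\Lambda_\Delta/d\Lambda_0\to1$ uniformly as $\Delta\to0$, and that*
$$\mathbb E_{\Lambda_0}\mathrm{KL}\{\Lambda_0(\cdot\mid U)\,\|\,\mu(\cdot\mid U)\}<R.$$

*(a) If $\Delta_n\to0$, then $\mathrm{TV}(r^{-1}\sum_{j=1}^rP_{j,\Delta_n}^n,\,P_{0,\Delta_n}^n)\to0$.*

*(b) Suppose also that, for small $\Delta$ and all $j\ge1$, the law of the data under $P_{j,\Delta}$ belongs to $\mathcal P_n(\epsilon)$ with parameter $\theta_0+\Delta$. If the law of $U$ is differentiable in quadratic mean at $0$ with nonsingular information $J_U$, then $\liminf_n\mathcal R_n(\tilde\theta_n,\epsilon)\ge\Psi(J_U)$ for all estimators.*

**Lemma 3.** *The minimum defining $\mathcal D$ is attained, and $\mathcal D(X,W)=\sup_{\phi\in\Phi}\mathbb E\log\phi(X,W)$.*

Let $\mu$ attain this minimum. The law $Q'=\mathbb E\mu_W$ has mean $\mathbb EW$, and $\mathrm{KL}(Q\|Q')\le\mathcal D(X,W)$ by convexity. Thus, on $\mathcal C$,
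$$\mathcal D(X,W)<R^*\quad\Longrightarrow\quad\mathbb EW\text{ is not degenerate}.\tag{C.1}$$
By Lemma 3, the constraint set in (2) is weakly compact. By (C.1), $\Gamma(W)$ has full rank on it. Hence $\sigma_R<\infty$.

**Lemma 4.** *Let $R<R^*$ and $v>\sigma_R^2$. There is an integer $k$ with the following property. Suppose $|\theta'-\theta_0|\le1/k$, and $\nu_1,\dots,\nu_k$ are laws of $(X,W)$ on $\mathcal K^2$ such that*
$$\mathrm{TV}\{\mathcal L_{\nu_l}(X),Q\}\le1/k,\qquad\mathbb E_{\nu_l}W(\theta')=0,\qquad\mathbb E_{\nu_l}\log\phi_l\le R+1/k.$$
*Then, for all $\theta\in\Theta$ and all unit vectors $b$,*
$$\max_l|\mathbb E_{\nu_l}W(\theta)|\ge|\theta-\theta'|/k,\tag{C.2}$$
$$\max_l\sup_a\Big[2a^\top\mathbb E_{\nu_l}\nabla W(\theta')b-\mathbb E_{\nu_l}\{a^\top W(\theta')\}^2-|a|^2/k\Big]\ge(c^\top b)^2/v.\tag{C.3}$$

Put $\iota_b(W)=\sup_a\{2a^\top\Gamma(W)b-a^\top V(W)a\}$. This is convex and lower semicontinuous in the law of $W$. When $\Gamma(W)$ has full rank, Lagrange duality gives
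$$\sigma^2(W)=\sup_b\{2c^\top b-\iota_b(W)\}.\tag{C.4}$$

### C.1 Proof of part (i)

First let $R>0$. Take a law in $\mathcal C$ with $\mathcal D\le R$ and a minimizing kernel $\mu_w$. Define $\Lambda_0$ by three branches, with $U$ recording the branch.

1. With probability $1-\tau-\tau'$, draw $(X,W)$ from the chosen law, include $W$ in $U$, and set $\mu(\cdot\mid U)=\mu_W$.
2. With probability $\tau>0$, draw $X\sim Q$, include $X$ in $U$, and let $\mu(\cdot\mid U)$ be the point mass at $X$.
3. With probability $\tau'>0$, draw $X\sim Q$ and set $\mu(\cdot\mid U)=Q$.

Then $X\sim Q$, and the divergence in Lemma 2 is at most $(1-\tau-\tau')R<R$. Let $\bar W$ be the mean of $\mu(\cdot\mid U)$. It satisfies $\mathbb E\bar W(\theta_0)=0$ and $V(\bar W)\succeq\tau V(X)$.

With $1_3$ the indicator of the third branch, define
$$\frac{d\Lambda_\Delta}{d\Lambda_0}=1+a_\Delta^\top\bar W(\theta_0)+1_3\,\tilde a_\Delta^\top X(\theta_0),$$
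where, with expectations taken under $\Lambda_0$,
$$a_\Delta=-\big[\mathbb E\,\bar W(\theta_0+\Delta)\bar W(\theta_0)^\top\big]^{-1}\mathbb E\bar W(\theta_0+\Delta),\tag{C.5}$$
$$\tilde a_\Delta=-\big[\tau'\,\mathbb E\,X(\theta_0+\Delta)X(\theta_0)^\top\big]^{-1}\mathbb E\big[X(\theta_0+\Delta)\{1+a_\Delta^\top\bar W(\theta_0)\}\big].$$
Both vectors are $O(|\Delta|)$, so $\Lambda_\Delta$ is a probability law for small $\Delta$. Under it, $\bar W(\theta_0+\Delta)$ and $X(\theta_0+\Delta)$ have mean zero. Every block therefore satisfies its moment condition under $P_{j,\Delta}$, and the membership requirement of Lemma 2(b) holds.

The density of $U$ is $1+a_\Delta^\top\bar W(\theta_0)$. This family is differentiable in quadratic mean with
$$J_U=\Gamma(\bar W)^\top V(\bar W)^{-1}\Gamma(\bar W),$$
which is nonsingular for small $\tau,\tau'$ by (C.1). By convexity of $\iota_b$,
$$\lim_{\tau'\to0}b^\top J_Ub\le(1-\tau)\iota_b(W)+\tau\iota_b(X).$$
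Since $c^\top J_U^{-1}c=\sup_b(2c^\top b-b^\top J_Ub)$, (C.4) gives
$$\liminf_{\tau\to0}\lim_{\tau'\to0}c^\top J_U^{-1}c\ge\sigma^2(W).$$
Lemma 2(b) and a supremum over $W$ prove (i).

Now let $R=0$. Then $\mathcal D=0$ forces $W=\mathbb E(X\mid W)$, so $\Gamma(W)=\Gamma(X)$ and $V(W)\preceq V(X)$. Thus $\sigma_0^2=\sigma^2(X)$. Use the second branch alone, so that all blocks coincide, and apply the local asymptotic minimax theorem directly. $\Box$

### C.2 Proof of part (ii)

Fix $v>\sigma_R^2$, and take $k$ from Lemma 4. Consider a local sequence with informative block $j$. No weight exceeds one, so
$$\sum_{i\text{ shown}}\log\phi_l(X_{i,j},W_{i,l})\le\log r .$$
Let $\nu_l$ be the average over $i$ of the conditional law of $(X_{i,j},W_{i,l})$ given the past. The withheld fraction is at most $2\delta+o_{\rm p}(1)$. The martingale law of large numbers gives
$$\mathbb E_{\nu_l}\log\phi_l\le R+2\delta\sup|\log\phi_l|+o_{\rm p}(1).$$
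For all sufficiently large $m\ge k$, the laws $\nu_1,\dots,\nu_k$ therefore satisfy the hypotheses of Lemma 4 w.p.a.1, with $\theta'=\theta_n$.

Condition 1(a) holds because $\mathcal K$ is bounded and the weights depend only on the past. The added signs give $\lambda_{\min}(V_n)\ge1/m$, and (C.2) gives the rest of Condition 1(b).

In the formula $b^\top H_nb=\sup_a(2a^\top\Gamma_nb-a^\top V_na)$, restrict $a$ to a single block. Then (C.3) gives $b^\top H_nb\ge(c^\top b)^2/v$ for every $b$, that is, $c^\top H_n^{-1}c\le v$. By Theorem 1, the limiting risk is at most $\mathbb E\ell_0(v^{1/2}\zeta_1)$. Let $v\downarrow\sigma_R^2$ and combine with part (i). $\Box$

## D Proof of Theorem 3

The identity
$$b^\top J(W)b=\sup_{a(\cdot)}\mathbb E\big[2a(W)^\top\nabla\rho(\theta_0)b-\{a(W)^\top\rho(\theta_0)\}^2\big]$$
shows that replacing $W$ by a function of $W$ cannot increase $J$. In particular, $J(W)\preceq J((W,T))=J(T)$. The next lemma is proved in Section G.5.

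**Lemma 5.** *Let $\mathcal W(R')$ be the set of finite-valued garblings with $I(T;D\mid W)\le R'$.*

*(a) If $R'<R^*$, then $\mathbb E|\mathbb E(A\rho\mid W)|$ and $\lambda_{\min}\{J(W)\}$ are bounded away from zero over $A\in\mathcal A$ and $W\in\mathcal W(R')$.*

*(b) If $R<R^*$, then $\lim_{\eta\downarrow0}\sup_{W\in\mathcal W(R+\eta)}\Psi(J(W))\le B$.*

### D.1 Proof of the lower bound

Fix a small $\epsilon>0$. Choose a finite quantization $T'$ of $T$ with $I(T;D\mid T')\le\epsilon^2<R^*$.

Suppose $R>0$, and take any garbling allowed in (5). A sufficiently fine finite quantization $W$ of it satisfies
$$(1-\epsilon)I(T;D\mid W)<R,\qquad I(T;D\mid W)<R^*.$$
Quantizing does not decrease $\Psi(J(\cdot))$, so it suffices to prove the lower bound $\Psi(J(W))$.

Under $\Lambda_0$, keep the law of $(W,T)$ and draw $D$ from
$$(1-\epsilon)\,\mathcal L(D\mid W,T')+\epsilon\,\mathcal L(D\mid W).\tag{D.1}$$
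This leaves the law of $(W,D)$ unchanged. By convexity,
$$I_{\Lambda_0}(T;D\mid W)\le(1-\epsilon)I(T;D\mid W)<R.$$
Since $I(T;D\mid W,T')\le\epsilon^2$, Pinsker's inequality puts $\Lambda_0$ within total variation $2\epsilon$ of the original law of $(W,T,D)$.

Let $\tilde\rho_w$ be $\rho(\theta_0)1\{|\rho(\theta_0)|\le t_0\}$, centered at its mean given $W=w$. Put
$$C_\Delta(w)=\mathbb E\{\rho(\theta_0+\Delta)\tilde\rho_w^\top\mid W=w\},$$
$$a_\Delta(W,T')=-C_\Delta(W)^{-1}\,\mathbb E_{\Lambda_0}\{\rho(\theta_0+\Delta)\mid W,T'\}.$$
The inverse exists for large $t_0$ and small $\Delta$. There are finitely many cells, so $a_\Delta=O(|\Delta|)$ uniformly.

Define $\Lambda_\Delta$ by adding to (D.1) the signed measure with density $a_\Delta^\top\tilde\rho_W$ with respect to $\mathcal L(D\mid W)$. Then $d\Lambda_\Delta/d\Lambda_0=1+O(|\Delta|)$ uniformly, and
$$\mathbb E_{\Lambda_\Delta}\{\rho(\theta_0+\Delta)\mid W,T\}=0.$$

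Apply Lemma 2 with $U=(W,D)$, $X=T$ and $\mu(\cdot\mid U)=\mathcal L(T\mid W)$, taking $d=D$ and $z_k=X_k$. The same construction applied to the original law of $(W,T,D)$ gives an ideal law. The data law under $P_{j,\Delta}$ therefore belongs to $\mathcal P_n(3\epsilon)$ for small $\Delta$. The density of $U$ is
$$1-\big[C_\Delta(W)^{-1}\mathbb E\{\rho(\theta_0+\Delta)\mid W\}\big]^\top\tilde\rho_W .\tag{D.2}$$
This family is differentiable in quadratic mean, and its information tends to $J(W)$ as $t_0\to\infty$. Lemma 2(b) gives the required bound, and $\epsilon$ was arbitrary.

If $R=0$, every allowed garbling has $\mathcal L(D\mid W)=\mathcal L(D\mid T)$, so $B=\Psi(J(T))$. Take $W=T'$ in the construction. Then $P_{j,\Delta}=P_{0,\Delta}$ and $U$ is sufficient. The local asymptotic minimax theorem gives the lower bound $\Psi(J(T'))\ge B$. $\Box$

### D.2 Proof of attainability

Consider a local sequence, with a nearby ideal law $P^\circ$ and relevant index $j$. Let $\kappa(w\mid z)$ be the average over $i$ of the conditional probability that $w_i=w$, given $z_i=z$ and the past. Hold this random kernel fixed. Draw a fresh $(D,z)\sim P^\circ$, put $T=z_j$, and draw $W\sim\kappa(\cdot\mid z)$. Then $W$ is a garbling. We first bound the information that it loses.

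Put $L=m^2+m$, and define
$$e_i=-\log\frac{w_{i,[d_i]}}{L},\qquad e_i^*=-\log\frac{m^2Q([d_i]\mid[z_{i,j}])+1}{L}.$$
Both lie in $[0,\log L]$. Unless $w_i$ was redrawn, $e_i\le-\log p_i([d_i])+1/m$.

The product of $p_i([d_i])$ over the shown observations is their marginal likelihood in the working model. A uniform Dirichlet mixture on $m$ cells is at least $(n+1)^{-m}$ times any multinomial likelihood of the same sequence. Hence
$$-\sum_{i\text{ shown}}\log p_i([d_i])\le\sum_{i\text{ shown}}e_i^*+\log r+m^2\log(n+1).$$
The fraction withheld or redrawn is at most $3\delta+o_{\rm p}(1)$, so
$$\frac1n\sum_{i=1}^ne_i\le\frac1n\sum_{i=1}^ne_i^*+R+\frac{1+\log L}m+o_{\rm p}(1).$$

Apply the martingale law of large numbers to both averages, and replace $P_n$ by $P^\circ$ at a cost of $O(\epsilon_n)$. Write $\mathsf H$ for Shannon entropy. By Gibbs' inequality, the left side is at least $\mathsf H([D]\mid W)-o_{\rm p}(1)$. The average on the right is at most $\mathsf H([D]\mid[T])+1/m+o_{\rm p}(1)$. Since $I(W;D)\ge I(W;[D])$, we obtain
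$$I(T;D\mid W)\le R+\eta_m+o_{\rm p}(1),\tag{D.3}$$
where $\eta_m=I(T;D)-I([T];[D])+(2+\log L)/m\to0$.

Take $m$ so large that $R+2\eta_m<R^*$. Condition 1(a) follows from the definition of $\mathcal M_n$. The $w$th block of $M_n$ is $\mathbb E_{P_n}\{\kappa(w\mid z)\rho(d;\cdot)\}$. The matrix $V_n$ is block diagonal with blocks $\mathbb E_{P_n}\{\kappa(w\mid z)\rho(d;\theta_n)^{\otimes2}\}$.

By (A.1), replacing $(P_n,\theta_n)$ by $(P^\circ,\theta_0)$ changes $V_n$, $\Gamma_n$ and $AM_n$ by $o(1)$, uniformly in $\kappa$ and $A\in\mathcal A$. Because $\kappa\ge\delta/|\mathbb W|$, the eigenvalues of $V_n$ are bounded away from zero, and $H_n=J(W)+o(1)$. By (A.2),
$$\inf_{\theta\ne\theta_n}\frac{|M_n(\theta)|}{|\theta-\theta_n|}\ge|\mathbb W|^{-1/2}\inf_{A\in\mathcal A}\mathbb E|\mathbb E(A\rho\mid W)|-o(1).$$
Condition 1(b) now follows from (D.3) and Lemma 5(a).

By Theorem 1, the limiting risk is at most $\sup_{W\in\mathcal W(R+2\eta_m)}\Psi(J(W))$. Lemma 5(b) and the lower bound complete the proof. $\Box$

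## E Proof of Theorem 4

(i) Fix a sufficiently large $m$. Condition 1(a) holds throughout $\mathcal M_n$ at the true parameter. By Markov's inequality, $\mathcal S_n=\{\theta:n|\bar h(\theta)|^2\le K_0^{1/2}/\alpha\}$ is honest. Its diameter is $O_{\rm p}(n^{-1/2})$ along local sequences by (B.1).

(ii) In Model G, choose $Q'$ with degenerate mean and $\mathrm{KL}(Q\|Q')<R$. Define $\Lambda_0$ by two branches.

1. With probability $1-\epsilon/2$, let $U$ be a fixed symbol, $X\sim Q$ and $\mu(\cdot\mid U)=Q'$.
2. Otherwise, let $U=X\sim Q'$, and let $\mu(\cdot\mid U)$ be the point mass at $X$.

The mean $\bar W$ of $\mu(\cdot\mid U)$ has degenerate expectation. Also $V(\bar W)$ is nonsingular, because $Q\ll Q'$. Define $P_{0,\Delta}$ by giving $U$ the density $1+a_\Delta^\top\bar W(\theta_0)$, with $a_\Delta$ as in (C.5).

In Model C, choose a degenerate garbling with $I(T;D\mid W)<R$. A sufficiently fine finite quantization keeps both properties. Apply the construction of Section D.1 to it, with $\epsilon/3$ in place of $\epsilon$.

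In both models, $(P_{j,0},\theta_0)\in\mathcal P_n(\epsilon)$ for $j\ge1$, and $(P_{0,\Delta},\theta_0+\Delta)\in\mathcal M_n$ for small $\Delta$. By Lemma 2(a) at $\Delta=0$, it suffices to bound the diameter under $P_{0,0}$.

Suppose the degeneracy comes from a second zero $\theta_1$. Then both $(P_{0,0},\theta_0)$ and $(P_{0,0},\theta_1)$ belong to $\mathcal M_n$. An honest set contains both points with probability at least $1-2\alpha-o(1)$. For affine moment functions this case always applies.

Otherwise the Jacobian annihilates a unit vector $b$. By (C.5) or (D.2), the density of $U$ at $\Delta=s_nb$ is $1+O(s_n^2)$. Hence
$$\mathrm{TV}(P_{0,s_nb}^n,P_{0,0}^n)=O(n^{1/2}s_n^2)\to0.$$
An honest set then contains both $\theta_0$ and $\theta_0+s_nb$ with probability at least $1-2\alpha-o(1)$. $\Box$

## F Proofs of Corollary 1 and Formula (1)

The case $R=0$ was identified in Sections C.1 and D.1.

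For (i), let $Q'$ be the equal mixture of the laws of $X$ and $-X$. Its mean is the zero function, and $\mathrm{KL}(Q\|Q')\le\log2$. Independently of $X$, set $W=0$ with probability $\tau=R/\log2$, and otherwise set $W=X$. Then $\mathcal D\le R$ by convexity, and $\sigma^2(W)=\sigma^2(X)/(1-\tau)$.

For (ii), a constant garbling is degenerate. Erasing $T$ with probability $R/I(T;D)$ loses information $R$ and gives the stated matrix.

We turn to (1). In Model G, write $X=a-b\theta$ and $W=\bar a-\bar b\theta$. Under $Q$, the signs $a$ and $b$ are independent with means $0$ and $\beta$. Rounding the slope randomly to $\pm1$, preserving its mean, cannot increase relative entropy. Thus $\mathcal D\ge\mathrm{kl}(\beta,\mathbb E\bar b)$, and $\mathcal D\le R$ implies
$$\sigma^2(W)=\mathbb E\bar a^2/(\mathbb E\bar b)^2\le\beta_R^{-2}.$$
The choice $W=a-\beta_R\theta$ has $\mathcal D=R$ and attains equality. The same rounding shows that the infimum in (3) is $\mathrm{kl}(\beta,0)$, attained by independent symmetric signs.

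In Model C, put $\bar z=\mathbb E(z\mid W)$. Then $J(W)=\beta^2\mathbb E\bar z^2$ and $I(W;D)=\mathbb E\,\mathrm{kl}(\beta\bar z,0)$. Degeneracy means $\bar z=0$, so $R^*=I(T;D)=\mathrm{kl}(\beta,0)$. The series $\mathrm{kl}(t,0)=\sum_{k\ge1}t^{2k}/\{2k(2k-1)\}$ gives $I(W;D)\le R^*\mathbb E\bar z^2$. Every garbling in (5) therefore has $\mathbb E\bar z^2\ge1-R/R^*$, and erasure attains equality. $\Box$

## G Proofs of Auxiliary Lemmas

### G.1 Proof of Lemma 1

Tightness follows from Condition 1(a). Fix $t\in\mathbb R^{\bar q}$, and put
$$f_l=t^\top\psi_l(\theta_n),\qquad u_i=f_{\langle h_i\rangle},\qquad\bar u_i=\mathbb E_{i-1}u_i .$$
Balls for $\|\cdot\|$ are totally bounded for $\|\cdot\|_\infty$. Also $\|h-\psi_{\langle h\rangle}\|_\infty\le\|h\|$, because $\psi_1=0$. The fourth moment bound therefore gives
$$\mathbb E_{i-1}\{u_i-t^\top h_i(\theta_n)\}^2\le\tau_n^2$$
for a deterministic $\tau_n\to0$. In particular, $|\bar u_i|\le\tau_n$. Moreover, $|u_i|\le|t|\min(N,2\|h_i\|)$.

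For large $n$, define the positive variable
$$L_n=\prod_{i=1}^n\frac{1+n^{-1/2}u_i}{1+n^{-1/2}\bar u_i}.$$
Then $\mathbb E(L_n\mid\xi)=1$ and $\mathbb EL_n^2\le(1+C/n)^n$. A Taylor expansion gives
$$\log L_n=t^\top S_n-\tfrac12t^\top V_nt+o_{\rm p}(1).\tag{G.1}$$

Let $O_\xi$ be the law of $o=(o_1,\dots,o_n)$ given $\xi$, and let $O'_\xi$ be the corresponding law after tilting by $L_n$. Put $\xi'_l=\xi_l(1+n^{-1/2}f_l)$. Given the earlier $o$'s, the law of $o_i$ on the event that it is shown is
$$\frac{\xi'_{\langle h_i\rangle}P_n(dx)}{1+n^{-1/2}\bar u_i}\quad\text{under }O'_\xi,\qquad\qquad\xi'_{\langle h_i\rangle}P_n(dx)\quad\text{under }O_{\xi'}.$$
These two kernels differ only in the probability of being shown. That probability is bounded away from $0$ and $1$, and it changes by $O(n^{-1/2}\tau_n)$. The chain rule gives $\mathrm{KL}(O'_\xi\|O_{\xi'})\le C\tau_n^2$.

Since the $\xi_l$ are independent and uniform,
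$$\mathrm{TV}\{\mathcal L(\xi),\mathcal L(\xi')\}\le Cn^{-1/2}\sum_{l\le N}|f_l|\le CN^2n^{-1/2}\to0.$$
Tilting by $L_n$ therefore changes the unconditional law of $o$ by $o(1)$ in total variation.

The pair $(V_n,\Gamma_n)$ is a function of $o$. Hence $\mathbb E\{L_nf(V_n,\Gamma_n)\}-\mathbb Ef(V_n,\Gamma_n)\to0$ for bounded continuous $f$. By (G.1) and uniform integrability, every weak limit satisfies
$$\mathbb E\big\{e^{t^\top S-t^\top Vt/2}f(V,\Gamma)\big\}=\mathbb Ef(V,\Gamma).$$
As $t$ and $f$ are arbitrary, this identifies the conditional moment generating function of $S$. $\Box$

### G.2 Proof of Lemma 2

(a) Let $L_j=dP^n_{j,\Delta_n}/dP^n_{0,\Delta_n}$. Under $P^n_{0,\Delta_n}$, given $U_1,\dots,U_n$, these variables are independent and identically distributed with mean one. Choose $R'$ strictly between the divergence and $R$.

Under $P^n_{1,\Delta_n}$, $\log L_1$ is a sum of $n$ independent and identically distributed terms. Uniform convergence of $d\Lambda_\Delta/d\Lambda_0$ makes these terms uniformly integrable, with means tending to the divergence. The weak law of large numbers gives
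$$\tau_n=\mathbb E_0\big[L_11\{L_1>e^{nR'}\}\big]=P^n_{1,\Delta_n}(\log L_1>nR')\to0.$$
Truncate each $L_j$ at $e^{nR'}$ and bound the conditional variance of the average. This gives
$$\mathbb E_0\Big|\frac1r\sum_jL_j-1\Big|\le2\tau_n+(e^{nR'}/r)^{1/2}\to0.$$

(b) The loss is bounded. By (a), for each fixed $t$, $\mathcal R_n(\tilde\theta_n,\epsilon)$ is at least the risk under $P^n_{0,t/\sqrt n}$ minus $o(1)$. Under $P_{0,\Delta}$, the data are a function of $U$ and an independent uniform variable, and this function does not depend on $\Delta$. The local asymptotic minimax theorem applied to this pair gives the claim. $\Box$

### G.3 Proof of Lemma 3

Let $\nu=\mathcal L(X,W)$. Let $\mathcal H$ be the linear space of continuous functions $\chi$ on $\mathcal K^2$ that are affine in the first argument and vanish on the diagonal. Let $\mathcal N$ be the set of laws on $\mathcal K^2$ under which $\mathbb E(X\mid W)=W$.

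A law belongs to $\mathcal N$ exactly when it integrates every $\chi\in\mathcal H$ to zero. So $\mathcal N$ is convex and weakly compact. By the chain rule and lower semicontinuity, $\mathcal D=\min_{\gamma\in\mathcal N}\mathrm{KL}(\nu\|\gamma)$, and the conditional law of a minimizer is an optimal kernel. We use the variational formula
$$\mathrm{KL}(\nu\|\gamma)=\sup_f\Big\{\int\log f\,d\nu+1-\int f\,d\gamma\Big\},$$
where $f$ ranges over positive continuous functions. Every $\phi\in\Phi$ integrates to one under each $\gamma\in\mathcal N$. Hence $\mathcal D\ge\int\log\phi\,d\nu$.

Conversely, the minimax theorem gives
$$\mathcal D=\sup_f\Big\{\int\log f\,d\nu+1-\max_{\gamma\in\mathcal N}\int f\,d\gamma\Big\}.$$
A second application, over all laws on $\mathcal K^2$, gives
$$\max_{\gamma\in\mathcal N}\int f\,d\gamma=\inf_{\chi\in\mathcal H}\max_{\mathcal K^2}(f-\chi).$$
For any $s$ exceeding this value, choose $\chi\in\mathcal H$ with $f\le s+\chi$. Then $\phi=1+\chi/s$ belongs to $\Phi$, and
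$$\int\log\phi\,d\nu\ge\int\log f\,d\nu-\log s\ge\int\log f\,d\nu+1-s .$$
Let $s$ decrease to that value and take the supremum over $f$. $\Box$

### G.4 Proof of Lemma 4

Suppose that there is a counterexample for every $k$. By a diagonal argument, pass to a subsequence along which the same inequality fails and each $\nu_l$ converges weakly to a limit $\nu_l^\infty$. Then
$$\nu_l^\infty\in\mathcal C,\qquad\mathbb E_{\nu_l^\infty}\log\phi_l\le R\qquad\text{for every }l.$$

If (C.2) fails, then (A.2) and compactness of $\mathcal A$ give a single $A\in\mathcal A$ such that every $\nu_l^\infty$ lies in
$$\mathcal B=\{\nu\in\mathcal C:\ A\,\mathbb E_\nu W=0\}.$$
If (C.3) fails, let $b$ be a limit point of the offending unit vectors. Passing to the limit for each fixed $a$ shows that every $\nu_l^\infty$ lies in
$$\mathcal B=\{\nu\in\mathcal C:\ \iota_b(W)\le(c^\top b)^2/v\}.$$

In either case, $\mathcal B$ is convex and compact. Lemma 3, the minimax theorem and density of the $\phi_l$ give
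$$\min_{\mathcal B}\mathcal D=\sup_l\min_{\nu\in\mathcal B}\mathbb E_\nu\log\phi_l\le R .$$
At a minimizer, $\mathbb EW$ is not degenerate, by (C.1). This contradicts the first definition of $\mathcal B$.

Under the second definition, nondegeneracy gives $\iota_b(W)>0$, so $c^\top b\ne0$. Whenever $\Gamma(W)^\top a=c$, optimizing over multiples of $a$ gives $\iota_b(W)\ge(c^\top b)^2/\{a^\top V(W)a\}$. Hence $\sigma^2(W)\ge v>\sigma_R^2$, which contradicts (2). $\Box$

### G.5 Proof of Lemma 5

(a) Suppose the first claim fails. By compactness of $\mathcal A$, there are $A\in\mathcal A$ and $W_k\in\mathcal W(R')$ such that $u(T)=\mathbb E(A\rho\mid T)$ satisfies $\mathbb E|\mathbb E(u\mid W_k)|\to0$. In particular, $\mathbb Eu=0$. We modify $W_k$ into an exactly degenerate garbling.

There is a bounded function $\varphi(T)$ such that $\mathbb E(u\varphi^\top)$ acts as the identity on the span of the support of $u$. To obtain it, truncate $u$ at a high level and multiply by the inverse, on that span, of the truncated second moment matrix.

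Let $\kappa(w\mid t)$ be the kernel of $W_k$, and put
$$b_w=\mathbb E(u\,1\{W_k=w\}),\qquad\tau=\sup|\varphi|\sum_w|b_w|\to0 .$$
Define
$$\kappa'(w\mid t)=(1-\tau)\kappa(w\mid t)+\big\{|b_w|\sup|\varphi|-(1-\tau)\varphi(t)^\top b_w\big\}.$$
The terms in braces are nonnegative. They sum to $\tau$, because $\sum_wb_w=0$. So $\kappa'$ defines a garbling $W'$, and
$$\mathbb E\{u\,\kappa'(w\mid T)\}=(1-\tau)b_w-(1-\tau)b_w=0.$$
Thus $W'$ is degenerate.

The garbling $W'$ uses $\kappa$ when an independent coin with success probability $1-\tau$ succeeds. Therefore $I(W';D)$ is at least $(1-\tau)I(W_k;D)$ minus the entropy of that coin. It follows that $I(T;D\mid W')\le R'+o(1)<R^*$, contradicting (4).

The claim about $J(W)$ follows from the first claim and the Cauchy–Schwarz bound
$$b^\top J(W)b\ge\{\mathbb E|G(W)b|\}^2/\mathbb E|\rho(\theta_0)|^2 .$$

(b) Let $R>0$ and $W\in\mathcal W(R+\eta)$. Form $W'$ by reporting $T$ with probability $\tau=\eta/(R+\eta)$ and $W$ otherwise, recording which was reported. Then
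$$I(T;D\mid W')\le R,\qquad J(W')=(1-\tau)J(W)+\tau J(T).$$
For small $\eta$, part (a) puts these matrices in a compact set of positive definite matrices. On that set $\Psi$ is uniformly continuous, and the claim follows.

Let $R=0$ and $I(T;D\mid W_k)\to0$. Pinsker's inequality and (A.1) give $G(W_k)-G(T)\to0$ and $\Sigma(W_k)-\Sigma(T)\to0$ in mean. By Condition 3, the matrices $G(W_k)^\top\Sigma(W_k)^{-1}G(W_k)$ are bounded in $L_2$. Hence $J(W_k)\to J(T)$, and $\Psi(J(W_k))\to B$. $\Box$
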